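\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\subjclass[2020]{Primary 42B10; Secondary 28A80, 41A17.}
\keywords{Fourier transform, Uncertainty principles, Annihilating pairs}
\title[Nazarov's inequality for homogeneous sets]
{Nazarov's inequality with the optimal exponent for homogeneous sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Nazarov's uncertainty principle in $\R^d$ with the conjectured constant $Ce^{C(|S||\Sigma|)^{1/d}}$ when one of the two sets is homogeneous and the other is arbitrary. For a general compact set $S$, the loss in the exponent is at most a power of the logarithm of $|S+S|/|S|$. As an application, we obtain Heisenberg's inequality in $L^p$ with non-radial weights and a constant of optimal order.
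\end{abstract}
\maketitle

\section{Introduction}
Let $e(t)=e^{2\pi it}$. We normalize the Fourier transform on $\R^d$ by
$$\widehat f(\xi)=\int_{\R^d}f(x)e(-\langle x,\xi\rangle)\,dx.$$
Heisenberg's uncertainty principle is the best known member of the family
\begin{equation}\label{eq:hup}
\norm{f}_q\le C\big(\norm{|x|^\alpha f}_q+\norm{|\xi|^\beta\widehat f}_p\big).
\end{equation}
Continuing the work of Cowling and Price \cite{CP}, Saucedo and Tikhonov \cite{ST} found all $1\le p,q\le\infty$ and $\alpha,\beta>0$ for which \eqref{eq:hup} is true. Since the weights are radial and increasing, these inequalities measure concentration on balls. Here we ask whether they keep their strength when balls are replaced by other sets of the same measure. We prove two results, one for \textit{sets} and one for \textit{weights}.

Below, $\norm{f}$ and $\norm{f}_E$ are the norms in $L^2$ and $L^2(E)$, $B(x,r)$ is an open ball, and $E(r)=E+B(0,r)$. Unless stated otherwise, the constants $C,C_0,C_1,\dots$ and those implied by $\lesssim$ depend only on $d$.

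\subsection{Nazarov's inequality}
For $S,\Sigma\subset\R^d$ of finite measure, let $\Lambda(S,\Sigma)$ be the least $\Lambda\ge0$ such that
\begin{equation}\label{eq:naz}
\norm{f}\le e^{\Lambda}\big(\norm{f}_{S^c}+\norm{\widehat f}_{\Sigma^c}\big),\qquad f\in L^2(\R^d).
\end{equation}
This quantity is symmetric in the two sets and increases with each of them. It is finite by the theorem of Amrein and Berthier \cite{AB}; see also Benedicks \cite{Be}. For $d=1$, Nazarov \cite{Na} proved the sharp estimate $\Lambda(S,\Sigma)\lesssim1+|S||\Sigma|$. In higher dimensions the expected bound is
\begin{equation}\label{eq:conj}
\Lambda(S,\Sigma)\lesssim1+(|S||\Sigma|)^{1/d},
\end{equation}
see \cite{Ja}. Two balls and a Gaussian show that it cannot be improved.

Jaming \cite{Ja} extended Nazarov's random periodization and obtained
\begin{equation}\label{eq:jam}
\Lambda(S,\Sigma)\lesssim1+\min\big(|S||\Sigma|,\ |S|^{1/d}w(\Sigma),\ w(S)|\Sigma|^{1/d}\big),
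\end{equation}
where $w$ is the mean width. After a linear change of variables, this gives \eqref{eq:conj} when one of the sets fills a fixed portion of a convex body.

We show that convexity can be replaced by the requirement that one of the sets be distributed evenly over its own parts. For $r\in2^{\mathbb Z}$, let $N(E,r)$ be the number of half-open dyadic cubes of side $r$ that meet $E$. The \textit{homogeneity constant} of a compact set $S$ of positive measure is
$$A(S)=\sup\frac{N(S\cap Q,r)\,N(S,R)}{N(S,r)}\ge1,$$
where the supremum is over dyadic $r\le R$ and dyadic cubes $Q$ of side $R$. Thus no cube contains more than $A(S)$ times the average share of $S$. Our main result reads as follows.

\begin{theorem}\label{th:main}
Let $S\subset\R^d$ be a compact set of positive measure, and let $\Sigma\subset\R^d$ be any set of finite measure. Then, with $c_d=3\cdot2^d-2$,
$$\Lambda(S,\Sigma)\lesssim\big(1+(|S||\Sigma|)^{1/d}\big)\log^{c_d}\big(3A(S)\big).$$
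\end{theorem}

We single out two cases. A compact set $X$ of diameter $1$ is Ahlfors regular with constant $K$ if, for some $0<\delta\le d$, it carries a measure $\mu$ with $K^{-1}r^\delta\le\mu(B(x,r))\le Kr^\delta$ for $x\in X$ and $0<r\le1$.

\begin{corollary}\label{cor:sets}
Let $\Sigma\subset\R^d$ be any set of finite measure.
\begin{enumerate}
\item For every compact set $S$ of positive measure,
$$\Lambda(S,\Sigma)\lesssim\big(1+(|S||\Sigma|)^{1/d}\big)\log^{c_d}\frac{3|S+S|}{|S|}.$$
\item If $S$ is the closed $h$-neighborhood of an Ahlfors regular set with constant $K$, then \eqref{eq:conj} holds with a constant depending only on $d$ and $K$, uniformly in $h>0$.
\end{enumerate}
\end{corollary}

\begin{remark}
1. These estimates do not involve the diameter of $S$, its convex hull, or the number of scales at which it has structure. They give \eqref{eq:conj} for arbitrarily thin neighborhoods of spheres and of regular Cantor sets, and for unions of equal, arbitrarily small balls centered at the lattice points of a box.

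2. We do not prove \eqref{eq:conj} for all pairs. Theorem \ref{th:main} shows that a pair with $|S||\Sigma|$ large and $\Lambda(S,\Sigma)\ge(|S||\Sigma|)^{1/d+\varepsilon}$ would have to be very irregular: the homogeneity constants of both sets would be exponentially large in a power of $|S||\Sigma|$, in every linear coordinate system.
\end{remark}

\subsection{Heisenberg's inequality with non-radial weights}
The exponent in \eqref{eq:conj} determines how the constant in Heisenberg's inequality depends on the power of the weight.

\begin{theorem}\label{th:hup}
Let $u,v:\R^d\to[0,\infty)$ be measurable. Assume that, for every $r\ge1$, we have $|\{v\le r\}|\le r^d$, and $\{u\le r\}$ lies in a compact set $S_r$ with $0<|S_r|\le r^d$ and $A(S_r)\le A$. Then, for $1\le p,q\le\infty$, $\alpha\ge d+1$ and $f,\widehat f\in L^1$,
\begin{equation}\label{eq:hup2}
\norm{f}_q\le\Big(\frac{C}{\alpha}\Big)^{\alpha/2}\big(\norm{u^\alpha f}_q+\norm{v^\alpha\widehat f}_p\big),\qquad C=C(d,A).
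\end{equation}
\end{theorem}

\begin{remark}
1. The factor $\alpha^{-\alpha/2}$ is optimal, as one sees from $u=v=2|x|$ and a Gaussian. The bound $\Lambda\lesssim1+|S||\Sigma|$ in \eqref{eq:jam} only leads to $\alpha^{-\alpha/(2d)}$.

2. Taking $p=q=\infty$ and $\alpha\to\infty$, we get a theorem of Hardy type: if $fe^{au^2}$ and $\widehat fe^{av^2}$ are bounded and $2ea>C(d,A)$, then $f=0$. Only the distribution function of $v$ matters here.
\end{remark}

\subsection{Homogeneous sets}
The following properties show that $A(S)$ is always finite, and they reduce Corollary \ref{cor:sets} to Theorem \ref{th:main}. Note that $r^dN(S,r)$ decreases to $|S|$ as $r$ decreases to $0$.

First, if $S\subset S'$ are compact, then
\begin{equation}\label{eq:A1}
A(S)\le A(S')^2|S'|/|S|.
\end{equation}
Indeed, $N(S\cap Q,r)N(S,R)\le A(S')N(S',r)$. Moreover, each dyadic cube of side $r$ meets $S'$ in measure at most $A(S')|S'|/N(S',r)$, so that $|S|\,N(S',r)\le A(S')|S'|\,N(S,r)$.

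Second, translating $S\cap Q$ by $\gtrsim N(S,R)$ points of $S$ that are $3R$-separated in the sup norm, we find that
\begin{equation}\label{eq:A2}
A(S)\lesssim\sup_rN(S+S,r)/N(S,r).
\end{equation}
In particular, $A(S)\lesssim1$ for convex bodies. Now let $K=|S+S|/|S|$, $s\in S$ and $S'=S-S+s$. By Theorem \ref{th:PR}, $|S'|\lesssim K^2|S|$, and $S'+S'$ is covered by $\lesssim K^5$ translates of $S'$. Hence $A(S)\lesssim K^{12}$ by \eqref{eq:A1} and \eqref{eq:A2}.

Third, let $\omega(r)=\sup_{x\in S}|S\cap B(x,r)|$. Covering a ball by smaller ones gives $\omega(2r)\lesssim\omega(r)$. If $|S\cap B(x,r)|\ge\omega(r)/M$ for all $x\in S$ and $r>0$, then
$$N(S\cap Q,r)\lesssim M\frac{\omega(R)}{\omega(r)},\qquad \frac{|S|}{\omega(r)}\lesssim N(S,r)\lesssim M\frac{|S|}{\omega(r)},$$
and so $A(S)\lesssim M^2$. This applies to the $h$-neighborhood of an Ahlfors regular set. For $h\le1$ and $x\in S$, the measure $|S\cap B(x,r)|$ is comparable to $r^d$ if $r\le h$ and to $h^{d-\delta}\min(r,1)^\delta$ if $r>h$. For $h>1$ it is comparable to $\min(r,h)^d$.

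\subsection{Structure of the paper}
Section \ref{s:local} treats sets that lie between two scales, and have dimension at most $m+\frac12$ when seen from the lower scale and at least $m-\frac12$ when seen from the upper one. We use translations in $d-m$ random directions together with modulations in the other $m$. The exponent $1/d$ comes from counting these operators.

In Section \ref{s:main} we cut the scales of a homogeneous set into $d+1$ ranges of this type, and prove Theorem \ref{th:main} by induction on $m$. Theorem \ref{th:hup} is proved in Section \ref{s:hup}. The Appendix states the three known theorems that we use.

\section{A local uncertainty principle}\label{s:local}
Counting the dimension of a space of concentrated functions goes back to Amrein and Berthier \cite{AB}. Nazarov \cite{Na} used such a count in his spreading lemma for lacunary series, to obtain an approximate linear relation between small translates. We adapt this idea to several variables, and begin with three lemmas. We write $[n]=\{0,\dots,n-1\}$, and $|c|$ for the Euclidean norm of a vector of coefficients.

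\begin{lemma}\label{l:dim}
If $\norm{\widehat g}_\Sigma\ge\frac12\norm{g}$ for all $g$ in a subspace of $L^2(\Omega)$, then its dimension is at most $4|\Omega||\Sigma|$. If $|\Omega||\Sigma|\le\frac14$, then $\Lambda(\Omega,\Sigma)\le\log3$.
\end{lemma}
\begin{proof}
The Fourier transform from $L^2(\Omega)$ to $L^2(\Sigma)$ has Hilbert--Schmidt norm $(|\Omega||\Sigma|)^{1/2}$, which gives the first claim. For the second, $g=f1_\Omega$ satisfies $\norm{g}\le\frac12\norm{g}+\norm{\widehat f}_{\Sigma^c}+\norm{f}_{\Omega^c}$.
\end{proof}

\begin{lemma}\label{l:conv}
Let $0\le k\le d$, $n\ge1$ and $R\ge2$. If $g\in L^2(\R^k)$ vanishes outside a set of diameter at most $R$, then
$$\Big\|\sum_{\nu\in[n]^k}c_\nu\,g\Big(\cdot-\frac{\nu}{dn}\Big)\Big\|\ge R^{-Cn}|c|\,\norm{g}.$$
\end{lemma}
\begin{proof}
The case $k=0$ is trivial. Let $P(\theta)=\sum c_\nu e(-\langle\nu,\theta\rangle)$, so that $\sup|P|\ge|c|$. By Theorem \ref{th:FM}, the inequality $|P|\ge R^{-Cn}|c|$ fails on a subset of $\mathbb T^k$ of measure at most $\frac12R^{-k}$. Hence the set
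$$G=\{\xi\in\R^k:|P(\xi/(dn))|\ge R^{-Cn}|c|\}$$
fills at least half of every cube of side $dn/R$. Theorem \ref{th:K} gives $\norm{\widehat g}_G\ge e^{-Cn}\norm{g}$, and Plancherel's identity concludes the proof.
\end{proof}

The third lemma is a Remez inequality for measures of dimension greater than $m-1$. Related results for Ahlfors regular sets are in \cite{BB}. We include a proof, since the dependence on $n$ and $H$ is essential for us.

\begin{lemma}\label{l:remez}
Let $1\le m\le d$, $s=m-\frac34$ and $H\ge2$. Let $\mu$ be a probability measure on $[-\frac12,\frac12]^m$ with $\iint|x-x'|^{-s}d\mu\,d\mu\le H$. Then every $P(x)=\sum_{\nu\in[n]^m}c_\nu e(\langle\nu,x\rangle)$ satisfies
$$\norm{P}_{L^\infty(\mu)}\ge H^{-Cn}|c|.$$
\end{lemma}
\begin{proof}
Restrict $\mu$ to the set where $\int|x-x'|^{-s}d\mu(x')\le2H$, and normalize. We obtain a probability measure $\sigma\le2\mu$ with $\sigma(B(x,\rho))\lesssim H\rho^s$ for all $x$ and $\rho$.

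We may assume that $\max_{\R^m}|P|=1$, so that $|c|\le1$. The function $\psi=\frac1n\log|P|$ is plurisubharmonic on $\mathbb C^m$, and $\psi(x+iy)\le C|y|$ by the maximum principle. For $x\in\R^m$, let $\psi_\rho(x)$ be the mean of $\psi$ over the ball of $\mathbb C^m$ with center $x$ and radius $\rho$. It is a non-decreasing convex function of $\log\rho$, and tends to $\psi(x)$ as $\rho\to0$. Put $\gamma_\rho=\psi_{2\rho}-\psi_\rho\ge0$.

By periodicity, there is a real point $x_0$ with $\psi(x_0)=0$ and $|x-x_0|\le m$. On the complex ball $B(x_0,m+1)$, the function $\psi$ is at most $C$ and has non-negative mean. It follows that $\psi_1(x)\ge-C$. Since $\psi_2\le C$, convexity gives
\begin{equation}\label{eq:g1}
\gamma_\rho\lesssim1,\qquad0<\rho\le1.
\end{equation}

Next, Jensen's formula shows that $y\mapsto\int_{\mathbb T^m}\psi(x+iy)\,dx$ is $2\pi$-Lipschitz in each variable. Therefore $\int_{\mathbb T^m}\gamma_\rho\,dx\lesssim\rho$. In terms of the Riesz measure $\Delta\psi\ge0$,
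$$\gamma_\rho(x)=\rho^{2-2m}\int\Phi\Big(\frac{\zeta-x}{\rho}\Big)\,d\Delta\psi(\zeta),$$
where $\Phi$ is a fixed continuous function, positive for $|\zeta|<2$ and zero elsewhere. Hence $\gamma_\rho(x)\lesssim\gamma_{2\rho}(x')$ whenever $|x-x'|\le\rho$. Averaging over real $x'$, we get, for $\rho\le1$,
\begin{equation}\label{eq:g2}
\int\gamma_\rho\,d\sigma\lesssim H\rho^{s-m}\int_{[-2,2]^m}\gamma_{2\rho}\,dx\lesssim H\rho^{1/4}.
\end{equation}
Combining \eqref{eq:g1} and \eqref{eq:g2},
$$\int(\psi_1-\psi)\,d\sigma=\sum_{l\ge1}\int\gamma_{2^{-l}}\,d\sigma\lesssim\sum_{l\ge1}\min(1,H2^{-l/4})\lesssim\log H.$$
Thus $\int\psi\,d\sigma\ge-C\log H$, as required.
\end{proof}

We can now state the local principle. The two scales are $a$ and $b$.

\begin{proposition}\label{p:local}
Let $m\in\{0,\dots,d\}$, $a,b,V>0$, $j\ge1$ and $H\ge2$. Let $S$ be a measurable set with $|S(2a)|\le V$ and
\begin{equation}\label{eq:lower}
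|S(2a)\cap B(x,\rho)|\le Ha^d(\rho/a)^{m+1/2},\qquad x\in\R^d,\ \rho\ge a.
\end{equation}
If $m\ge1$, assume also that $S(2a)$ lies in a ball of radius $3b$ and
\begin{equation}\label{eq:upper}
|S(2a)\cap B(x,\rho)|\le HV(\rho/b)^{m-1/2},\qquad x\in\R^d,\ \rho>0.
\end{equation}
Put $\Sigma'=\Sigma(j/b)$ if $m\ge1$, and $\Sigma'=\Sigma$ if $m=0$. If $V|\Sigma'|\le j^d$, then
$$\Lambda(S,\Sigma)\lesssim j\log H.$$
\end{proposition}
\begin{proof}
By dilation and translation, we may assume that $a=1$ and that the ball is centered at the origin. Let $\Omega=S(1)$, $k=d-m$ and $s=m-\frac34$.

{\it Step 1. Choice of coordinates.} Let $\Pi$ be a uniformly random $k$-dimensional subspace, and let $\pi$ be the orthogonal projection onto $\Pi^\perp$. The \textit{cell} of $x\in\Omega$ is the connected component of $\Omega\cap(x+\Pi)$ that contains $x$. Its diameter $D(x)$ is lower semicontinuous in $(x,\Pi)$, because $\Omega$ is open.

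Suppose that $D(x)>4R$ with $R\ge2$; in particular, $k\ge1$. Then the cell contains points at every distance in $[R,2R]$ from $x$. The unit discs of $x+\Pi$ around these points lie in
$$F=\{x'\in S(2):R/2\le|x'-x|<3R\}.$$
Thus $F\cap(x+\Pi)$ has $k$-dimensional measure $\gtrsim R$. By polar coordinates and \eqref{eq:lower}, the expectation of this measure is $C\int_F|x'-x|^{-m}dx'\lesssim HR^{1/2}$. Consequently,
$$\mathbb P(D(x)>4R)\lesssim HR^{-1/2},\qquad\text{and so}\qquad\mathbb E\,D(x)^{1/4}\lesssim H.$$
If $m\ge1$, then $\mathbb E|\pi x|^{-s}=C|x|^{-s}$, since $s<m$. Also, \eqref{eq:upper} gives $\int_\Omega(b/|x-x'|)^sdx'\lesssim HV$ for $x\in\Omega$. As in the proof of the projection theorem \cite[Chapter 9]{Ma}, we can therefore fix $\Pi$ such that
\begin{equation}\label{eq:plane}
\int_\Omega D(x)^{1/4}dx\lesssim HV,\qquad\int_\Omega\int_\Omega\frac{b^s\,dx\,dx'}{|\pi x-\pi x'|^s}\lesssim HV^2,
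\end{equation}
where the second condition is omitted if $m=0$. After a rotation, we write $x=(y,z)\in\R^k\times\R^m$ with $z=\pi x$.

Fix $f\in L^2$. We will construct measurable sets $\Omega=\Omega_0\supset\Omega_1\supset\cdots$, each a union of cells, with $|\Omega_i|\le2^{-i}V$. At each stage we control
$$\varepsilon_i=\norm{f}_{(S\cap\Omega_i)^c}+\norm{\widehat f}_{\Sigma^c}.$$
The construction stops when $2^{-i}j^d\le\frac14$. Assume that $\Omega_i$ is given and that $2^{-i}j^d>\frac14$.

{\it Step 2. A linear relation.} Let $n$ be the least positive integer with $n^d>4\cdot2^{-i}j^d$. Then $n\le8\cdot2^{-i/d}j$. Put $\ell=8db$ and $g=f1_{S\cap\Omega_i}$, and consider the $n^d$ functions
$$g_{\nu,\nu'}(y,z)=e(\langle\nu',z\rangle/\ell)\,g\Big(y-\frac{\nu}{dn},z\Big),\qquad\nu\in[n]^k,\ \nu'\in[n]^m.$$
Each of these translations has length less than $1$, so it moves a point of $S$ within its cell. Hence $g_{\nu,\nu'}\in L^2(\Omega_i)$. Since $|\nu'|/\ell<j/b$, we also have $\norm{\widehat{g_{\nu,\nu'}}}_{(\Sigma')^c}\le\norm{\widehat g}_{\Sigma^c}\le\varepsilon_i$.

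Now $n^d>4|\Omega_i||\Sigma'|$. By Lemma \ref{l:dim}, some combination $h=\sum c_{\nu,\nu'}g_{\nu,\nu'}$ with $|c|=1$ satisfies $\norm{\widehat h}_{\Sigma'}\le\frac12\norm{h}$. Therefore
\begin{equation}\label{eq:rel}
\norm{h}\le2\norm{\widehat h}_{(\Sigma')^c}\le2n^{d/2}\varepsilon_i.
\end{equation}
We write
$$h(y,z)=\sum_{\nu\in[n]^k}P_\nu(z/\ell)\,g\Big(y-\frac{\nu}{dn},z\Big).$$
One of the trigonometric polynomials $P_\nu$, say $P$, has a coefficient vector of norm at least $n^{-d/2}$.

{\it Step 3. Removing half of the set.} Let
$$R=C_1(2^iH)^4,\qquad Z=\{z:|P(z/\ell)|<n^{-d/2}(2^iH)^{-C_2n}\}.$$
For large $C_1$, \eqref{eq:plane} gives $|\{x\in\Omega:D(x)>R\}|\le2^{-i-2}V$. For large $C_2$, we also have $|\Omega\cap\pi^{-1}Z|\le2^{-i-2}V$. Indeed, $Z$ is empty if $m=0$. If $m\ge1$ and the bound fails, consider the image of normalized Lebesgue measure on $\Omega\cap\pi^{-1}Z$ under $x\mapsto z/\ell$. By \eqref{eq:plane}, its $s$-energy is $\lesssim4^iH$, and this contradicts Lemma \ref{l:remez}. Thus
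$$\Omega_{i+1}=\{x\in\Omega_i:D(x)>R\text{ or }\pi x\in Z\}$$
is a union of cells and has measure at most $2^{-i-1}V$.

The restriction of $h$ to a cell $\Gamma\subset\R^k\times\{z\}$ equals
$$\sum_\nu P_\nu(z/\ell)\,(1_\Gamma g)\Big(\cdot-\frac{\nu}{dn},z\Big).$$
We apply Lemma \ref{l:conv} on every cell in $\Omega_i\setminus\Omega_{i+1}$, sum the squares over the cells with a given $z$, and integrate in $z$. This yields
$$\norm{g}_{\Omega_i\setminus\Omega_{i+1}}\le R^{Cn}n^{d/2}(2^iH)^{C_2n}\norm{h}.$$
In view of \eqref{eq:rel}, $\varepsilon_{i+1}\le\exp\big(C2^{-i/d}j(i+\log H)\big)\varepsilon_i$.

Finally, at the last index $I$, Lemma \ref{l:dim} gives $\norm{f}\le3\varepsilon_I$. The proposition follows, because $\sum_i2^{-i/d}(i+\log H)\lesssim\log H$.
\end{proof}

\section{Nazarov's inequality}\label{s:main}
\subsection{Main result}
Fix a compact set $S$ of positive measure, and write $A=A(S)$ and $N(r)=N(S,r)$. Choose a dyadic $r_0$ with $r_0^dN(r_0)\le2|S|$. For $0\le m\le d$, let $a_m$ be a minimizer of
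$$N(r)\,r^{m+1/2}\qquad\text{over dyadic }r\ge r_0,$$
and put $V_m=a_m^dN(a_m)$. Selecting scales from the graph of $\log N$ is a familiar device in fractal geometry; see, e.g., \cite{KS}.

Since $r^dN(r)$ is non-decreasing, $a_d=r_0$. Multiplying the minimality inequalities for $a_m$ and $a_{m-1}$, we see that $a_m\le a_{m-1}$. We prove the following more general statement.

\begin{theorem}\label{th:ind}
Let $0\le m\le d$, $\kappa=d+1-m$ and $c_m=3\cdot2^m-2$. Let $E\subset S$ and $0<V\le V_m$ satisfy $a_m^dN(E,a_m)\le V$. Then, for every $\Sigma$ of finite measure,
$$\Lambda\big(E(\kappa a_m),\Sigma\big)\lesssim\big(1+(V|\Sigma|)^{1/d}\big)\log^{c_m}\frac{3AV_m}{V}.$$
\end{theorem}

Theorem \ref{th:main} follows by taking $m=d$, $E=S$ and $V=V_d\le2|S|$.

\subsection{Proof of Theorem \ref{th:ind}}
We first check that consecutive scales fit Proposition \ref{p:local}.

\begin{lemma}\label{l:scales}
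Let $a=a_m$ and $S^*=S((d+3)a)$. Then
$$|S^*\cap B(x,\rho)|\lesssim Aa^d(\rho/a)^{m+1/2},\qquad\rho\ge a.$$
If $m\ge1$ and $b=a_{m-1}$, then also
$$|S^*\cap B(x,\rho)|\lesssim A\frac{V_mb^d}{V_{m-1}}(\rho/b)^{m-1/2},\qquad\rho>0.$$
\end{lemma}
\begin{proof}
Let $\rho\ge a$, and let $r$ be dyadic with $r\le\rho<2r$. By the definition of $A$,
$$|S^*\cap B(x,\rho)|\lesssim Aa^dN(a)/N(r).$$
It remains to insert $N(r)\ge N(a)(a/r)^{m+1/2}$ or $N(r)\ge N(b)(b/r)^{m-1/2}$. For $\rho<a$, use $\rho^d\le a^d(\rho/a)^{m-1/2}$ and $(b/a)^{m-1/2}\le N(a)/N(b)$.
\end{proof}

To pass from one range of scales to the next, we localize with a window. Given $b>0$ and $t\ge1$, there is a bounded function $\phi$ supported in $B(0,b)$ such that
\begin{equation}\label{eq:window}
\norm{\phi}=1,\qquad\norm{\widehat\phi}_{B(0,\tau)^c}\le e^{-t},\qquad\tau=C_0t/b,\quad C_0\ge1.
\end{equation}
For example, take a multiple of the $\lceil t\rceil$-th convolution power of the indicator of a centered cube of side $b/(d\lceil t\rceil)$. For $\eta,x\in\R^d$, define $f_\eta$ and $f^x$ by
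$$\widehat{f_\eta}=\widehat f\;\widehat\phi(\cdot-\eta),\qquad f^x=f\,\phi(\cdot-x).$$
By the theorems of Fubini and Plancherel, for every measurable set $Y$,
\begin{align}
\int\norm{\widehat{f_\eta}}_Y^2\,d\eta&=\norm{\widehat f}_Y^2,\qquad\int\norm{f^x}_Y^2\,dx=\norm{f}_Y^2,\label{eq:id1}\\
\int\norm{\widehat{f^x}}_Y^2\,dx&=\int_Y|\widehat f|^2*|\widehat\phi|^2.\label{eq:id2}
\end{align}

\begin{proof}[Proof of Theorem \ref{th:ind}]
For $m=0$ we have $|E((\kappa+2)a_0)|\lesssim V$, and the claim follows from Lemma \ref{l:scales} and Proposition \ref{p:local} with $H=CA$.

Let $m\ge1$, and assume the theorem for $m-1$. Put $a=a_m$, $b=a_{m-1}$, $c=c_{m-1}$, and
$$L=\log\frac{3AV_m}{V}\ge1,\qquad t=K\big(1+(V|\Sigma|)^{1/d}\big)L^{2c+2},$$
where $K=K(d)\ge4$ will be chosen last. Since $2c+2=c_m$, it suffices to show that $\Lambda(E(\kappa a),\Sigma)\le t$. Take $\phi$ and $\tau$ as in \eqref{eq:window}, and let $\norm{f}=1$.

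We will construct sets $E=E_0\supset E_1\supset\cdots$ with
$$b^dN(E_i,b)\le W_i:=2^{-i}V_{m-1},$$
while controlling
$$\varepsilon_i=\norm{f}_{E_i(\kappa a)^c}+\norm{\widehat f}_{\Sigma^c}+e^{-t}.$$
Homogeneity gives $N(E_i,a)\le N(E_i,b)AN(a)/N(b)$, whence
\begin{equation}\label{eq:U}
a^dN(E_i,a)\le U_i:=\min(V,2^{-i}AV_m)\le V\min(1,2^{-i}e^L).
\end{equation}
The construction stops when $|E_i(\kappa a)||\Sigma|\le\frac14$. This happens eventually, because $|E_i(\kappa a)|\lesssim U_i$. Suppose that $E_i$ is given and that we have not stopped, so that $U_i|\Sigma|\gtrsim1$. Define
$$j=j_i=C_4\,t^{1/2}(U_i|\Sigma|)^{1/(2d)},$$
with a large $C_4$ to be fixed in Step 2. Then $1\le j\le t$, provided that $K\ge C_4^2$.

{\it Step 1. Localization in frequency.} Let
$$G=\{\eta\in\R^d:W_i\,|\Sigma\cap B(\eta,\tau)|>j^d\}.$$
A $2\tau$-separated subset of $G$ has at most $W_i|\Sigma|j^{-d}$ points. Hence
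\begin{equation}\label{eq:G}
|G(3\tau)|\lesssim\tau^dW_i|\Sigma|j^{-d}.
\end{equation}
Put $F=E_i((\kappa+1)b)$. For $\eta\notin G$, the induction hypothesis, applied to $E_i$ and $W_i$, gives
$$\Lambda\big(F,\Sigma\cap B(\eta,\tau)\big)\le\Delta:=Cj(L+i)^c.$$
The function $f_\eta$ is the convolution of $f$ with a kernel supported in $B(0,b)$. Thus, on $F^c$, it depends only on the restriction of $f$ to $E_i(\kappa a)^c$. By \eqref{eq:window} and \eqref{eq:id1},
$$\int\Big(\norm{f_\eta}_{F^c}^2+\norm{\widehat{f_\eta}}_{(\Sigma\cap B(\eta,\tau))^c}^2\Big)d\eta\le\varepsilon_i^2.$$
It follows that $\int_{G^c}\norm{f_\eta}^2d\eta\le2e^{2\Delta}\varepsilon_i^2$. If $\xi\notin G(\tau)$, then $B(\xi,\tau)\subset G^c$, and so $\int_{G^c}|\widehat\phi(\xi-\eta)|^2d\eta\ge\frac12$. We conclude that
\begin{equation}\label{eq:freq}
\norm{\widehat f}_{G(\tau)^c}\le2e^\Delta\varepsilon_i.
\end{equation}

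{\it Step 2. Localization in space.} Let $Y$ be the union of the dyadic cubes $Q$ of side $b$ for which
$$a^dN(E_i\cap Q,a)>C_3U_ib^d/W_i.$$
By \eqref{eq:U}, there are at most $W_i/(C_3b^d)$ such cubes. Therefore, for a large $C_3$, the set
$$E_{i+1}=E_i\cap Y((2\kappa+2)b)$$
satisfies $b^dN(E_{i+1},b)\le W_i/2=W_{i+1}$.

Let $x\notin Y((\kappa+1)b)$ and $S^x=E_i(\kappa a)\cap B(x,b)$. The ball $B(x,(\kappa+1)b)$ meets boundedly many dyadic cubes of side $b$, and none of them lies in $Y$. Hence
$$|S^x(2a)|\le V':=CU_ib^d/W_i,\qquad C\ge1.$$
Moreover, $S^x(2a)\subset S^*\cap B(x,3b)$, and
$$\frac{V_mb^d}{V_{m-1}V'}\le\frac{2^{-i}V_m}{U_i}\le\frac{V_m}{V}.$$
By Lemma \ref{l:scales}, the set $S^x$ satisfies \eqref{eq:lower} and \eqref{eq:upper} with $V'$ in place of $V$ and with $H=CAV_m/V$. Since $j/b\le\tau$, estimate \eqref{eq:G} gives
$$V'\,|G(2\tau+j/b)|\le C\,U_i|\Sigma|\,t^dj^{-d}\le j^d,$$
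if $C_4$ is large. Thus Proposition \ref{p:local} yields
\begin{equation}\label{eq:loc}
\Lambda\big(S^x,G(2\tau)\big)\lesssim jL,\qquad x\notin Y((\kappa+1)b).
\end{equation}

On the other hand, by \eqref{eq:window}--\eqref{eq:id2} and \eqref{eq:freq},
\begin{align*}
\int\Big(\norm{f^x}_{(S^x)^c}^2+\norm{\widehat{f^x}}_{G(2\tau)^c}^2\Big)dx
&\le\norm{f}_{E_i(\kappa a)^c}^2+\norm{\widehat f}_{G(\tau)^c}^2+e^{-2t}\\
&\le5e^{2\Delta}\varepsilon_i^2.
\end{align*}
Applying \eqref{eq:loc} to $f^x$ and integrating, we obtain
$$\norm{f}_{Y((\kappa+2)b)^c}^2\le\int_{Y((\kappa+1)b)^c}\norm{f^x}^2dx\le10e^{CjL+2\Delta}\varepsilon_i^2.$$
Since $E_i(\kappa a)\cap Y((\kappa+2)b)\subset E_{i+1}(\kappa a)$, we arrive at
\begin{equation}\label{eq:step}
\varepsilon_{i+1}\le\exp\big(Cj_i(L+i)^c\big)\varepsilon_i,
\end{equation}
with $C$ independent of $K$.

{\it Step 3. Summation.} By \eqref{eq:U},
\begin{align*}
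\sum_ij_i(L+i)^c&\lesssim t^{1/2}(V|\Sigma|)^{1/(2d)}\sum_{i\ge0}\min(1,2^{-i}e^L)^{1/(2d)}(L+i)^c\\
&\lesssim t^{1/2}(V|\Sigma|)^{1/(2d)}L^{c+1}\le K^{-1/2}t.
\end{align*}
Choose $K$ so large that the product of the factors in \eqref{eq:step} is at most $e^{t/2}$. At the last index $I$, Lemma \ref{l:dim} gives
$$1\le3\varepsilon_I\le3e^{t/2}\big(\norm{f}_{E(\kappa a)^c}+\norm{\widehat f}_{\Sigma^c}\big)+3e^{-t/2}.$$
As $t\ge4$, the last term is less than $\frac12$, and $6e^{t/2}\le e^t$. Hence $\Lambda(E(\kappa a),\Sigma)\le t$.
\end{proof}

\section{Heisenberg's inequality in $L^p$}\label{s:hup}
We first transfer \eqref{eq:naz} to $L^1$.

\begin{lemma}\label{l:L1}
Let $|S|,|\Sigma|\le M$ with $M\ge1$, and let $\Lambda=\Lambda(S,\Sigma)$. If $f,\widehat f\in L^1$, then
$$\norm{f}_1+\norm{\widehat f}_1\le3Me^{2\Lambda}\theta,\qquad\theta=\norm{f}_{L^1(S^c)}+\norm{\widehat f}_{L^1(\Sigma^c)}.$$
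\end{lemma}
\begin{proof}
Note that $f\in L^2$. Let $P$ be multiplication by $1_S$, and let $Q$ be the Fourier multiplier with symbol $1_\Sigma$. Applying \eqref{eq:naz} to $Pf$, we get
$$e^{-2\Lambda}\norm{Pf}^2\le\norm{(I-Q)Pf}^2=\langle P(I-Q)Pf,Pf\rangle.$$
Now $P(I-Q)Pf=P(I-Q)f+PQ(I-P)f$, and the norm of this function is at most
$$|S|^{1/2}\norm{\widehat f}_{L^1(\Sigma^c)}+|\Sigma|^{1/2}\norm{f}_{L^1(S^c)}\le M^{1/2}\theta.$$
Hence $\norm{f}_{L^1(S)}\le M^{1/2}\norm{Pf}\le Me^{2\Lambda}\theta$. By symmetry, the same bound holds for $\norm{\widehat f}_{L^1(\Sigma)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hup}]
Let $r=\sqrt\alpha$, $S=S_r$ and $\Sigma=\{v\le r\}$. By Theorem \ref{th:main}, $\Lambda(S,\Sigma)\le C(d,A)\alpha$. On $S^c$ we have $u^{-\alpha}\le r^{-\alpha}$, and
$$\int_{u>r}u^{-\alpha}\le\int_r^\infty\alpha\rho^{d-\alpha-1}d\rho\le(d+1)r^{d-\alpha}.$$
Thus $\norm{u^{-\alpha}}_{L^{q'}(S^c)}\le(d+1)r^{d-\alpha}$, and likewise for $v$. Lemma \ref{l:L1} and H\"older's inequality give
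$$\norm{f}_q\le\norm{f}_1+\norm{\widehat f}_1\le3(d+1)\alpha^de^{2C(d,A)\alpha}\alpha^{-\alpha/2}\big(\norm{u^\alpha f}_q+\norm{v^\alpha\widehat f}_p\big),$$
which implies \eqref{eq:hup2}.
\end{proof}

\section{Appendix. Known inequalities}
We state the quoted results in the form in which they are used above.

\begin{theorem}[Fontes-Merz \cite{FM}; Nazarov \cite{Na} for $k=1$]\label{th:FM}
Let $P$ be a trigonometric polynomial with spectrum in $[n]^k$, and let $E\subset\mathbb T^k$ have positive measure. Then
$$\sup_{\mathbb T^k}|P|\le(14k/|E|)^{k(n-1)}\sup_E|P|.$$
\end{theorem}

\begin{theorem}[Kovrijkine {\cite[Theorem 3]{Ko}}]\label{th:K}
Let $g\in L^2(\R^k)$ be supported in a cube of side $R$, and let $G\subset\R^k$ fill at least half of every cube of side $l$, all cubes being parallel to the axes. Then
$$\norm{\widehat g}_G\ge e^{-C(k)(1+Rl)}\norm{g}.$$
\end{theorem}

\begin{theorem}[Pl\"unnecke--Ruzsa; see \cite{TV}]\label{th:PR}
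Let $S\subset\R^d$ be compact, with $0<|S+S|\le K|S|$. Then $|S-S|\lesssim K^2|S|$, and $S+S-S-S$ is covered by $\lesssim K^5$ translates of $S-S$.
\end{theorem}

The last result is usually formulated for finite sets. Applying it to the corners of the small dyadic cubes that meet $S$, one gets the bound for $|S-S|$, and also $|S+S+S-S-S|\lesssim K^5|S|$. The covering is then obtained from a maximal disjoint family of translates $x+S$ with $x\in S+S-S-S$.

\end{document}
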